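\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}

\newtheorem{problem}{Problem}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\ER}{\mathbb{R}}
\newcommand{\EC}{\mathbb{C}}
\newcommand{\MR}{\mathcal{R}}
\newcommand{\MV}{\mathcal{V}}
\newcommand{\MH}{\mathcal{H}}
\newcommand{\MS}{\mathcal{S}}
\newcommand{\MD}{\mathcal{D}}
\newcommand{\ddb}{\sqrt{-1}\partial\overline\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ree}{\operatorname{Re}}
\newcommand{\Imm}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\title{Almost Everywhere Metric Lower Bounds and Total Collapse for Geodesics in the Space of K\"ahler Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

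\begin{document}
\maketitle

\begin{abstract}
We study the metrics along geodesics with arbitrary smooth endpoints. We prove a monotonicity formula for the volume forms of the standard non-degenerate approximation. We show that, up to a null set, a geodesic is non-degenerate exactly where this approximation converges at a linear rate. If that happens almost everywhere, the approximation converges strongly in $W^{2,p}$ and the K-energy converges. It need not happen. Every real-analytic K\"ahler metric is joined to real-analytic metrics, arbitrarily close to it in the uniform norm, by geodesics whose K\"ahler forms vanish identically on an open set at every intermediate time. With smooth endpoints, the forms can vanish on nearly the whole manifold.
\end{abstract}

\section{Introduction}
\subsection{Background and Subject}
Let $(\MV,\omega_0)$ be a compact K\"ahler manifold of dimension $n$, and let
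\[\MH=\{\varphi\in C^\infty(\MV)\mid \omega_0+\ddb\varphi>0\}.\]
Semmes \cite{Se} and Donaldson \cite{Do} identified the geodesic equation in $\MH$ with a homogeneous complex Monge-Amp\`ere equation. We consider that equation together with its usual approximation. Let $\MR\subset\EC$ be a bounded domain with smooth boundary, and let $\beta$ be a smooth area form on $\overline\MR$. Put $M=\MR\times\MV$, let $\Omega_0$ be the pullback of $\omega_0$ to $M$, and put $\mu=\beta\wedge\Omega_0^n$.

\begin{problem}[Dirichlet Problem on a Product Space]\label{prob}
Given $\epsilon\ge0$ and $F\in C^\infty(\partial\MR\times\MV)$ with $F(\tau,\ast)\in\MH$ for all $\tau\in\partial\MR$, find $\Phi^\epsilon$ such that
\begin{align}
(\Omega_0+\ddb\Phi^\epsilon)^{n+1}&=(n+1)\epsilon\,\mu &&\text{in }M,\label{eq:MA}\\
\Omega_0+\ddb\Phi^\epsilon&\ge0&&\text{in }M,\\
\Phi^\epsilon&=F&&\text{on }\partial M.
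\end{align}
\end{problem}

We write $\Phi=\Phi^0$ and $\Omega=\Omega_0+\ddb\Phi$. For $\epsilon>0$ we write $\Omega_\epsilon=\Omega_0+\ddb\Phi^\epsilon$. By the work of Chen \cite{Ch} and B\l ocki \cite{Bl}, the solution is unique, and for $\epsilon>0$ it is smooth on $\overline M$. For $\epsilon$ in a bounded range,
\begin{align}\label{eq:apriori}
0<\Omega_\epsilon\le C(\Omega_0+\beta).
\end{align}
As $\epsilon$ decreases to $0$, $\Phi^\epsilon$ increases uniformly to $\Phi$.

The geodesic from $\varphi_0$ to $\varphi_1$ is the following special case. Take $\MR=\{1<|\tau|<e\}$, $t=\log|\tau|$, $\beta=\ddb(t^2/2)$, and $F=\varphi_j$ on $\{t=j\}$. The solutions then depend only on $(t,z)\in[0,1]\times\MV$, and $\Phi^\epsilon$ is Chen's $\epsilon$-geodesic. The geodesic is $C^{1,1}$ \cite{CTW}, and in general it is no better \cite{LV,DL}.

The maximum rank problem asks for a lower bound on $\omega_0+\ddb\Phi(\tau,\ast)$; see \cite[Section 2]{Da}. Hu \cite{Hu1} proved that this form is at least $\frac12\omega_0$ when the boundary values are small in $C^2$, by an estimate for $\Omega_\epsilon$ that is uniform in $\epsilon$. See also \cite{CFH,Hu2}. For general data there is no such bound.
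\begin{itemize}
\item Ross and Witt Nystr\"om \cite{RWN} found a solution over the disc with $\Omega=0$ on an open set.
\item Xiao and Yao \cite{XY} recently constructed geodesics with smooth endpoints that are independent of time on an open set, where the fiberwise rank is $n-1$.
\item Guo and Sheng \cite{GS} constructed geodesics whose fiberwise form vanishes at a ramification point of a branched cover.
\end{itemize}

These results leave three questions. What lower bounds survive for arbitrary data, and how can one locate the set where the metric degenerates? Do the metrics $\Omega_\epsilon$ converge to $\Omega$ strongly? Is degeneration prevented by analyticity of the endpoints, or by closeness of the two \emph{metrics} rather than of their potentials?

The second question arises when one studies the K-energy through $\epsilon$-geodesics \cite{CLP,Li}. To our knowledge, strong convergence has been established only under special hypotheses, such as a uniform lower bound or an affine K-energy.

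\subsection{Main Results of the Paper}
Define the fiberwise volume ratios and the \emph{degenerate set} by
\[f_\epsilon=\frac{\beta\wedge\Omega_\epsilon^n}{\mu},\qquad f=f_0=\frac{\beta\wedge\Omega^n}{\mu},\qquad \MD=\{f=0\}.\]
The set $\MD$ is defined up to a null set. By (\ref{eq:apriori}), a lower bound for $f_\epsilon$ or $f$ is equivalent to a lower bound for the corresponding fiberwise metric.

Let $\eta$ solve $-\ddb\eta=\beta$ in $\MR$, with $\eta=0$ on $\partial\MR$. For geodesics, $\eta=t(1-t)/2$. Let $\nu$ be the probability measure on $M$ proportional to $\eta\mu$.

The first three theorems hold for Problem \ref{prob} with no smallness assumption on $F$.

\begin{theorem}[Monotonicity]\label{thm:mono}
The function $\epsilon\mapsto\int_M\log f_\epsilon\,d\nu$ is non-decreasing on $[0,\infty)$. As $\epsilon\to0$ it tends to $\int_M\log f\,d\nu\in[-\infty,\infty)$. Moreover,
\begin{align}\label{eq:ratio}
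\int_M\frac{f}{f_\epsilon}\,d\nu\le1\qquad\text{for every }\epsilon>0.
\end{align}
\end{theorem}

In particular $f_\epsilon\ge\lambda f$ outside a set of $\nu$-measure at most $\lambda$, uniformly in $\epsilon$ and in the data. The next theorem reduces the maximum rank problem, almost everywhere, to a $C^0$ problem.

\begin{theorem}[Location of the Degenerate Set]\label{thm:rate}
Let $w_\epsilon=(\Phi-\Phi^\epsilon)/\epsilon\ge0$.
\begin{enumerate}
\item[(a)] We have $\int_Mw_\epsilon f\,\mu\le\int_M\eta\,\mu$. Hence $w_\epsilon$ is bounded in measure on $M\setminus\MD$.
\item[(b)] On $\MD$, $w_\epsilon\to+\infty$ in measure as $\epsilon\to0$.
\item[(c)] Suppose that $w_\epsilon\le A\eta$ on a measurable set $E$, for a sequence $\epsilon\to0$. Then
\[\int_E|\log f|\,\mu\le C(1+A),\]
where $C$ depends only on the data of Problem \ref{prob}.
\end{enumerate}
\end{theorem}

\begin{theorem}[Convergence of the Metrics]\label{thm:conv}
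Let $\Lambda$ be an upper bound for $f_\epsilon$, $0\le\epsilon\le1$. Then
\begin{align}\label{eq:defect}
\limsup_{\epsilon\to0}\int_M(f_\epsilon-f)^2\,d\nu\le\Lambda^2\nu(\MD).
\end{align}
If $\MD$ is a null set, then $\Phi^\epsilon\to\Phi$ strongly in $W^{2,p}(M)$ for every $p<\infty$. For a geodesic with $\MD$ null, the K-energy of $\Phi^\epsilon(t,\ast)$ converges to that of $\Phi(t,\ast)$ for every $t$.
\end{theorem}

The last theorem answers the third question negatively, with the largest possible loss of rank.

\begin{theorem}[Total Collapse]\label{thm:collapse}
Let $(\MV,\omega_0)$ be any compact K\"ahler manifold, and let $0<\delta<\frac12$.
\begin{enumerate}
\item[(a)] Suppose $\omega_0$ is real-analytic. There is a real-analytic $\varphi_1\in\MH$ with
\[|\ddb\varphi_1|_{\omega_0}<\delta,\qquad|\nabla^2\varphi_1|_{\omega_0}\le C(n),\]
such that the geodesic from $0$ to $\varphi_1$ has $\Omega=0$ on an open subset of $(0,1)\times\MV$ that meets every slice $\{t\}\times\MV$, $0<t<1$.
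\item[(b)] There are $\varphi_0,\varphi_1\in\MH$ and an open set $U\subset\MV$ with $\int_{\MV\setminus U}\omega_0^n<\delta$, such that the geodesic from $\varphi_0$ to $\varphi_1$ has $\Omega=0$ on $(\delta,1-\delta)\times U$.
\end{enumerate}
\end{theorem}

Part (a) applies to every K\"ahler-Einstein or constant scalar curvature metric, since these are real-analytic. It shows that in Hu's theorem the real Hessian cannot be replaced by the complex Hessian. This remains true for analytic data with bounded real Hessian, even if one asks only that the fiberwise form be nonzero almost everywhere.

\begin{remark}
Two problems are not settled here. We do not know whether $\MD$ is null for generic smooth data in all dimensions. We also do not know whether $f_\epsilon\to f$ strongly when $\MD$ has positive measure. In that case we prove only (\ref{eq:defect}).
\end{remark}

\subsection{Notation}
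We put $N=n+1$, $\hat\omega=\Omega_0+\beta$ and $\MS=\{\zeta\in\EC\mid0<\Ree\zeta<1\}$. In Sections \ref{sec:compare}--\ref{sec:conv}, constants $C$ depend on the data of Problem \ref{prob} and not on $\epsilon$.

By (\ref{eq:apriori}), $\Phi\in W^{2,p}(M)$ for all $p<\infty$, and $\Omega$ has bounded coefficients. Its Bedford-Taylor products agree with the pointwise ones. The continuity of these products under uniform convergence gives
\begin{align}\label{eq:weak}
\Omega_\epsilon\to\Omega,\qquad f_\epsilon\to f\qquad\text{weakly-$\ast$ in }L^\infty.
\end{align}
Suppose $S$ is a closed real $(n,n)$-form with bounded coefficients, and $a,b\in\bigcap_pW^{2,p}(M)$ are real functions vanishing on $\partial M$. Then
\begin{align}\label{eq:ibp}
-\int_Ma\,\ddb b\wedge S=\int_M\sqrt{-1}\,\partial a\wedge\overline\partial b\wedge S=-\int_Mb\,\ddb a\wedge S.
\end{align}

\subsection{Structure of the Paper}
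In Section \ref{sec:compare} we compare the solutions for two values of $\epsilon$ and prove Theorem \ref{thm:mono}. In Section \ref{sec:rate} we estimate $\log f_\epsilon$ by duality and prove Theorem \ref{thm:rate}. Section \ref{sec:conv} contains the proof of Theorem \ref{thm:conv}.

Section \ref{sec:collapse} proves Theorem \ref{thm:collapse} and is independent of the earlier sections. It uses families of holomorphic strips in the plane, which are constructed in Appendix \ref{sec:plane}.

\section{Comparing Two Solutions}\label{sec:compare}
\subsection{The Main Inequality}
Inequality (\ref{eq:energy}) below expresses the familiar concavity of the Aubin-Yau energy. We evaluate its left side by integrating by parts in the total space.

\begin{proposition}\label{prop:two}
Let $0\le\epsilon'<\epsilon$. Then
\begin{align}
\int_M(\Phi^{\epsilon'}-\Phi^\epsilon)f_{\epsilon'}\,\mu&\le(\epsilon-\epsilon')\int_M\eta\,\mu,\label{eq:energy}\\
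\epsilon\int_M\frac{f_{\epsilon'}}{f_\epsilon}\,d\nu+n\epsilon'\int_M\Big(\frac{f_\epsilon}{f_{\epsilon'}}\Big)^{1/n}d\nu&\le\epsilon+n\epsilon'.\label{eq:two}
\end{align}
The second integral in (\ref{eq:two}) is omitted when $\epsilon'=0$.
\end{proposition}

\begin{proof}
Write $\Theta=\Omega_\epsilon$, $\Theta'=\Omega_0+\ddb\Phi^{\epsilon'}$ and $v=\Phi^{\epsilon'}-\Phi^\epsilon$. Then $\ddb v=\Theta'-\Theta$, and $v=0$ on $\partial M$. Put
\[I_j=\int_Mv\,\beta\wedge\Theta^j\wedge\Theta'^{\,n-j},\qquad0\le j\le n.\]
By (\ref{eq:ibp}),
\[I_{j+1}-I_j=\int_M\sqrt{-1}\,\partial v\wedge\overline\partial v\wedge\beta\wedge\Theta^j\wedge\Theta'^{\,n-j-1}\ge0.\]
Since $\beta=-\ddb\eta$, (\ref{eq:ibp}) also gives
\begin{align}\label{eq:Ij}
I_j=\int_M\eta\,(\Theta-\Theta')\wedge\Theta^j\wedge\Theta'^{\,n-j}.
\end{align}
The sum of these integrals telescopes. Therefore
\[I_0\le\frac1N\sum_{j=0}^nI_j=\frac1N\int_M\eta\,(\Theta^N-\Theta'^{\,N})=(\epsilon-\epsilon')\int_M\eta\,\mu,\]
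which is (\ref{eq:energy}). Combining it with (\ref{eq:Ij}) for $j=0$, we get
\begin{align}\label{eq:mixed}
\int_M\eta\,\Theta\wedge\Theta'^{\,n}\le(\epsilon+n\epsilon')\int_M\eta\,\mu.
\end{align}

It remains to bound the integrand from below. Taking the Schur complement of the fiberwise block, we write
\[\Theta=\frac{\epsilon}{f_\epsilon}\,\beta+\Theta_1,\]
where $\Theta_1\ge0$ has rank $n$ and has the same fiberwise block as $\Theta$. The coefficient of $\beta$ is determined by (\ref{eq:MA}).

If $\epsilon'=0$, this already gives $\Theta\wedge\Theta'^{\,n}\ge\epsilon(f/f_\epsilon)\mu$. If $\epsilon'>0$, decompose $\Theta'$ in the same way. Then
\begin{align*}
\Theta\wedge\Theta'^{\,n}&\ge\frac{\epsilon}{f_\epsilon}\,\beta\wedge\Theta_1'^{\,n}+\frac{n\epsilon'}{f_{\epsilon'}}\,\beta\wedge\Theta_1\wedge\Theta_1'^{\,n-1}\\
&\ge\Big[\epsilon\,\frac{f_{\epsilon'}}{f_\epsilon}+n\epsilon'\Big(\frac{f_\epsilon}{f_{\epsilon'}}\Big)^{1/n}\Big]\mu,
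\end{align*}
by the arithmetic-geometric mean inequality on the fiber. Inserting this in (\ref{eq:mixed}) proves (\ref{eq:two}).
\end{proof}

\subsection{Proof of Theorem \ref{thm:mono}}
For $\epsilon'=0$, (\ref{eq:two}) is (\ref{eq:ratio}). Jensen's inequality then gives $\int\log f\,d\nu\le\int\log f_\epsilon\,d\nu$.

For $\epsilon'>0$, put $X=\log(f_\epsilon/f_{\epsilon'})$. Use $e^{-X}\ge1-X$ and $e^{X/n}\ge1+X/n$ in (\ref{eq:two}). We obtain $(\epsilon-\epsilon')\int X\,d\nu\ge0$, which is the monotonicity.

Finally, for $\delta>0$, concavity of the logarithm gives
\begin{align}\label{eq:tangent}
\log f_\epsilon\le\log(f+\delta)+\frac{f_\epsilon-f}{f+\delta}.
\end{align}
By (\ref{eq:weak}), $\limsup_{\epsilon\to0}\int\log f_\epsilon\,d\nu\le\int\log(f+\delta)\,d\nu$. Letting $\delta\to0$ finishes the proof.\qed

\section{Estimating the Metric by the Potential}\label{sec:rate}
In this section $0<\epsilon\le1$ and $T=\Omega_\epsilon^n$. The operator $u\mapsto\ddb u\wedge T$ is a positive multiple of the Laplacian of $\Omega_\epsilon$. So it satisfies the maximum principle, and its Dirichlet problem is smoothly solvable.

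\subsection{A Duality Estimate}
The first lemma is the form, for $\epsilon>0$, of the subharmonicity that underlies convexity of the K-energy; compare \cite{BB,CLP}.

\begin{lemma}\label{lem:CL}
There is a constant $C_1$ such that $\ddb\log f_\epsilon\wedge T\ge-C_1\mu$.
\end{lemma}

\begin{proof}
By (\ref{eq:MA}), the Ricci form of $\Omega_\epsilon$ does not depend on $\epsilon$, and so it is at least $-C\hat\omega$. Also $\tr_{\Omega_\epsilon}\beta=f_\epsilon/\epsilon$. The Chern-Lu inequality \cite{Lu} for the projection $(M,\Omega_\epsilon)\to(\MR,\beta)$ gives
\[\Delta_{\Omega_\epsilon}\log f_\epsilon\ge-C\tr_{\Omega_\epsilon}\hat\omega.\]
Multiply by $\Omega_\epsilon^N/N$. This gives $\ddb\log f_\epsilon\wedge T\ge-C\hat\omega\wedge T$, and (\ref{eq:apriori}) finishes the proof.
\end{proof}

\begin{proposition}\label{prop:dual}
For $A>0$ let $E_{\epsilon,A}=\{\Phi^\epsilon-\Phi^{2^N\epsilon}<A\epsilon\eta\}\subset M$. Then
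\[\int_{E_{\epsilon,A}}|\log f_\epsilon|\,\mu\le C(1+A).\]
\end{proposition}

\begin{proof}
Let $h$ solve $\ddb h\wedge T=0$, with $h=\log f_\epsilon$ on $\partial M$. These boundary values depend only on $F$, so $|h|\le C$. Put
\[m=h-\log f_\epsilon,\qquad\kappa=-\ddb m\wedge T+C_1\mu.\]
Then $m=0$ on $\partial M$, and $\kappa\ge0$ by Lemma \ref{lem:CL}. Since $f_\epsilon\le C$, we have $|\log f_\epsilon|\le m+C$ and $mf_\epsilon\le C$. So (\ref{eq:ibp}) gives
\begin{align}\label{eq:kappa}
\int_M\eta\,\kappa=\int_Mmf_\epsilon\,\mu+C_1\int_M\eta\,\mu\le C.
\end{align}

Take a smooth function $0\le\chi\le1$ with compact support in $E_{\epsilon,A}$. Solve
\[-\ddb q\wedge T=\chi\mu,\qquad q=0\text{ on }\partial M.\]
We claim that $0\le q\le A\eta$. The first inequality is the maximum principle.

For the second, the arithmetic-geometric mean inequality gives $\Omega_{2^N\epsilon}\wedge T\ge2\Omega_\epsilon^N$. Hence
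\[-\ddb\big(\Phi^\epsilon-\Phi^{2^N\epsilon}\big)\wedge T\ge N\epsilon\,\mu.\]
By the maximum principle, $q\le(\Phi^\epsilon-\Phi^{2^N\epsilon})/(N\epsilon)$. Thus $q\le A\eta$ on the support of $\chi$. Outside this support, $\ddb(q-A\eta)\wedge T=Af_\epsilon\mu\ge0$. Since $q-A\eta=0$ on $\partial M$, the claim follows.

Now (\ref{eq:ibp}) and (\ref{eq:kappa}) give
\[\int_M\chi m\,\mu=\int_Mq\,(\kappa-C_1\mu)\le A\int_M\eta\,\kappa\le CA.\]
Let $\chi$ increase to the characteristic function of $E_{\epsilon,A}$, and use $|\log f_\epsilon|\le m+C$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rate}}
Part (a) is (\ref{eq:energy}) with $\epsilon'=0$. For the other parts, note that $\Phi^\epsilon\le\Phi$ implies
\begin{align}\label{eq:incl}
\{w_{2^N\epsilon}\le A\eta\}\subset E_{\epsilon,\,2^NA+1}.
\end{align}

Since $f_\epsilon\ge0$, (\ref{eq:weak}) shows that $f_\epsilon\to0$ in $L^1(\MD)$. For every $L>0$, Proposition \ref{prop:dual} and (\ref{eq:incl}) give
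\[\mu\big(\MD\cap\{w_{2^N\epsilon}\le A\eta\}\big)\le\mu\big(\MD\cap\{f_\epsilon>e^{-L}\}\big)+\frac{C(1+A)}{L}.\]
Let $\epsilon\to0$ and then $L\to\infty$. As $A$ is arbitrary and $\eta>0$ in $M$, this proves (b).

In (c), Proposition \ref{prop:dual} and (\ref{eq:incl}) give $-\int_E\log f_\epsilon\,\mu\le C(1+A)$ along a sequence $\epsilon\to0$. By (\ref{eq:tangent}) and (\ref{eq:weak}), the same bound holds for $-\int_E\log(f+\delta)\,\mu$. Let $\delta\to0$ and use the upper bound for $f$.\qed

\begin{remark}
Every subsolution of Problem \ref{prob} lies below $\Phi^\epsilon$. To prove that a geodesic is non-degenerate almost everywhere, it therefore suffices to construct subsolutions that are within $O(\epsilon)$ of it in measure. No estimate of their second derivatives is needed.
\end{remark}

\section{Convergence of the Metrics}\label{sec:conv}
We prove Theorem \ref{thm:conv}. Fix $\delta>0$ and let $Y=\{f>\delta\}$. By (\ref{eq:ratio}),
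\[\frac1{\Lambda^2}\int_Y(f-f_\epsilon)^2\,d\nu\le\int_Y\Big(\frac f{f_\epsilon}+\frac{f_\epsilon}f-2\Big)d\nu\le1+\int_Y\frac{f_\epsilon}f\,d\nu-2\nu(Y).\]
By (\ref{eq:weak}), the right side tends to $1-\nu(Y)$. Outside $Y$ we use $(f-f_\epsilon)^2\le\Lambda(f+f_\epsilon)$. The integral of this bound over $M\setminus Y$ has a limit that is at most $2\Lambda\delta$. Letting $\delta\to0$ proves (\ref{eq:defect}).

Now suppose that $\MD$ is null, so that $f_\epsilon\to f$ in measure. Let $g_\epsilon$ and $g$ be the fiberwise blocks of $\Omega_\epsilon$ and $\Omega$. On $Y$, $g$ has a uniform positive lower bound, so the eigenvalues $\lambda_1,\dots,\lambda_n$ of $g^{-1}g_\epsilon$ are bounded. Their sum tends weakly to $n$, and their product tends to $1$ in measure. Therefore
\[\int_Y\Big(\frac1n\sum_j\lambda_j-\prod_j\lambda_j^{1/n}\Big)\mu\longrightarrow0.\]
The integrand is non-negative and vanishes only when all the $\lambda_j$ are equal. It follows that $g_\epsilon\to g$ in measure on $Y$.

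Since $\Omega^N=0$, there is a bounded measurable $(1,0)$-vector field $X$ on $Y$ with $d\tau(X)=1$ and $\Omega(X,\ast)=0$. The non-negative functions $|X|^2_{\Omega_\epsilon}$ tend weakly to $0$, hence in $L^1(Y)$. By the Cauchy-Schwarz inequality, $\Omega_\epsilon(X,\ast)\to0$ in measure on $Y$. So all components of $\Omega_\epsilon$ converge in measure on $Y$.

As $\delta$ is arbitrary, (\ref{eq:apriori}) gives $\Omega_\epsilon\to\Omega$ in $L^p(M)$ for all $p<\infty$. Thus $\Delta_{\hat\omega}(\Phi^\epsilon-\Phi)\to0$ in $L^p$. The boundary values of $\Phi^\epsilon-\Phi$ vanish, so the $L^p$ estimate for the Dirichlet problem gives convergence in $W^{2,p}$.

Finally, consider a geodesic. Up to normalization, the K-energy of $\Phi^\epsilon(t,\ast)$ is the entropy
\[H_\epsilon(t)=\int_{\{t\}\times\MV}f_\epsilon\log f_\epsilon\,\omega_0^n\]
plus energy terms, and the energy terms are continuous under uniform convergence of potentials \cite{BB}. We have just shown that $H_\epsilon\to H_0$ in $L^1(0,1)$. Integrating Lemma \ref{lem:CL} over the fibers gives $H_\epsilon''\ge-C$. The functions $H_\epsilon$ are uniformly bounded, so they are equicontinuous on compact subsets of $(0,1)$. The function $H_0$ is continuous, because the K-energy is convex along the geodesic \cite{BB,CLP}. Hence $H_\epsilon(t)\to H_0(t)$ for $0<t<1$. At the endpoints the two are equal.\qed

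\section{Total Collapse}\label{sec:collapse}
\subsection{A Criterion}
We trap the geodesic between a fixed subsolution and a family of holomorphic strips.

\begin{lemma}\label{lem:trap}
Let $\psi$ be a continuous $\omega_0$-plurisubharmonic function with $\psi\le\varphi_0$ and $\psi\le\varphi_1$. Suppose that $\omega_0+\ddb\psi=0$ on an open set $W$. Let $u:\overline\MS\to W$ be continuous, holomorphic in $\MS$, and such that $\varphi_j=\psi$ on $u(\{\Ree\zeta=j\})$ for $j=0,1$. Then the geodesic satisfies
\[\Phi(t,u(t))=\psi(u(t)),\qquad0<t<1.\]
\end{lemma}

\begin{proof}
The comparison principle gives $\Phi\ge\psi$. The function
\[\zeta\mapsto\Phi(\Ree\zeta,u(\zeta))-\psi(u(\zeta))\]
is bounded and subharmonic in $\MS$, is continuous on $\overline\MS$, and vanishes on $\partial\MS$. By the Phragm\'en-Lindel\"of principle it is at most $0$.
\end{proof}

Consequently $\Omega=0$ on any open set filled by such points $(t,u(t))$.

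\subsection{Proof of Theorem \ref{thm:collapse}(a)}
In this subsection $C$ depends only on $n$. We fix a small $\delta_1>0$, depending on $\delta$ and $n$.

\emph{Step 1. Coordinates near a Lagrangian torus.}
Take a real-analytic Darboux chart whose differential at the origin is unitary. Let $K_0$ be the image of a product of $n$ circles of small radius $R$. It is a real-analytic Lagrangian torus, and in the angle coordinates its induced metric is a constant multiple of $\sum dx_j^2+O(R)$. Complexifying the angles gives holomorphic coordinates
\[z=x+\sqrt{-1}y\in\EC^n/2\pi\mathbb Z^n\]
near $K_0=\{y=0\}$.

Near $K_0$, the form $\omega_0$ has a real-analytic potential $\rho$ with $\rho=0$ and $d\rho=0$ on $K_0$. This is standard (compare \cite{GSt}), and we recall the proof. Let $\phi$ be a local potential. Since $K_0$ is Lagrangian, the restriction of $\partial\phi$ to $K_0$ is closed. Locally it equals $da$, where $a$ is real-analytic and $2\Ree a=\phi$ on $K_0$. Extend $a$ holomorphically and put $\rho=\phi-2\Ree a$. These local functions agree on overlaps, because a pluriharmonic function vanishing together with its differential on $K_0$ is zero.

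The assertion of the theorem is unchanged if $\omega_0$ and $\varphi_1$ are multiplied by the same constant. After such a rescaling, choose first $R$ and then $r$ so small that $b=\rho-|y|^2$ satisfies
\begin{align}\label{eq:b}
|b|\le\delta_1|y|^2,\qquad|Db|\le\delta_1|y|,\qquad|D^2b|\le\delta_1\qquad\text{on }\{|y|\le2r\}.
\end{align}
We also take $r<1$ so small that the Christoffel symbols of $\omega_0$ are bounded by $1/r$ there.

\emph{Step 2. A smooth endpoint.}
Apply Lemma \ref{lem:spiral} with parameters $\delta_1$ and $r_0=\delta_1r$. It provides a function $\sigma$ on the cylinder $\EC/2\pi\mathbb Z$, a real-analytic closed curve $\gamma_1=\{\sigma=0\}$, and a function $k(z)=\sigma(z)^2-(\Imm z)^2$.

Let $\chi(y)$ be a cutoff function with $0\le\chi\le1$, equal to $1$ for $|y|\le r$, supported in $\{|y|<2r\}$, and satisfying $|D^j\chi|\le Cr^{-j}$ for $j=1,2$. Put
\[\varphi=\chi(y)\Big(\sum_{j=1}^nk(z_j)-b\Big),\]
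extended by zero to $\MV$. By (\ref{eq:b}) and (\ref{eq:k}),
\begin{align}\label{eq:phi}
|\varphi|\le C\delta_1r^2,\qquad|\ddb\varphi|_{\omega_0}\le C\delta_1,\qquad|\nabla^2\varphi|_{\omega_0}\le C.
\end{align}

Let $c=r^2/2$. Put $\psi=-\min(\rho,c)$ on $\{|y|\le2r\}$ and $\psi=-c$ elsewhere. On the tube, $\rho+\psi=\max(0,\rho-c)$, so $\psi$ is $\omega_0$-plurisubharmonic. On
\[W=\{\rho<c\}\subset\{|y|<r\}\]
we have $\omega_0+\ddb\psi=0$. Clearly $\psi\le0$, with equality on $K_0$. Moreover,
\[\varphi-\psi=\sum_j\sigma(z_j)^2\quad\text{on }W,\qquad\varphi-\psi=c+\varphi\ge c/2\quad\text{outside }W.\]
So $\varphi-\psi$ vanishes exactly on the real-analytic torus $K_1=\gamma_1\times\dots\times\gamma_1\subset W$. Since $d\sigma\ne0$ on $\gamma_1$, there is $c'>0$ with
\begin{align}\label{eq:growth}
\varphi-\psi\ge c'\dist(\ast,K_1)^2\qquad\text{on }\MV.
\end{align}

\emph{Step 3. An analytic endpoint.}
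The sheaf $\mathcal I$ of real-analytic functions vanishing on $K_1$ is coherent. We use Cartan's Theorems A and B for real-analytic manifolds \cite{Ca,Gr}: a coherent sheaf is generated by its global sections and has no higher cohomology. They provide real-analytic functions $a,p_1,\dots,p_l$ on $\MV$ such that the $p_i$ generate $\mathcal I$ at every point and $a+\rho\in\mathcal I^2$ near $K_1$.

The function $\varphi-a$ vanishes together with its differential on $K_1$. By Taylor's formula and a partition of unity,
\[\varphi=a+\sum_{i,j}c_{ij}\,p_ip_j\]
with $c_{ij}\in C^\infty(\MV)$. Replace the $c_{ij}$ by real-analytic functions close to them in $C^2$ \cite{Gr}, and call the result $\varphi_1$.

If the approximation is close enough, (\ref{eq:phi}) holds for $\varphi_1$, and $|\varphi_1-\varphi|\le c'\dist(\ast,K_1)^2$. By (\ref{eq:growth}), $\varphi_1\ge\psi$, with equality on $K_1$. For small $\delta_1$, $\varphi_1$ belongs to $\MH$ and satisfies the required bounds.

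\emph{Step 4. The geodesic.}
Let $G$ and $U_t\subset G$ be as in Lemma \ref{lem:spiral}. For small $\delta_1$, $\overline G^{\,n}\subset W$. Given $z\in U_t^n$, choose for each $j$ a strip $u_j$ through $(t,z_j)$.

The map $u=(u_1,\dots,u_n)$ sends $\{\Ree\zeta=0\}$ into $K_0$ and $\{\Ree\zeta=1\}$ into $K_1$, and $u(t)=z$. By Lemma \ref{lem:trap}, $\Phi=\psi$ on
\[\{(t,z)\mid z\in U_t^n\}.\]
This set is open and meets every slice, and $\Omega=0$ on it.\qed

\begin{remark}
This example shows that the general estimate $\Phi-\Phi^\epsilon\le C\epsilon^{1/(n+1)}$ is optimal, even for analytic and uniformly close metrics. That estimate follows by using $(1-s)\Phi+s\Phi^1$, with $s=\epsilon^{1/N}$, as a subsolution. Conversely, on a ball where $\Omega=0$, the function $\Phi^\epsilon-\Phi\le0$ is plurisubharmonic, with Monge-Amp\`ere density at least a fixed multiple of $\epsilon$. Comparison with a quadratic function shows that $\Phi-\Phi^\epsilon$ is at least a fixed multiple of $\epsilon^{1/N}$ at the center.
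\end{remark}

\subsection{Proof of Theorem \ref{thm:collapse}(b)}
We first record a standard fact. If $\Gamma\subset\EC$ is a finite disjoint union of compact smooth arcs, there is a smooth strictly subharmonic function $\rho_\Gamma\ge0$ on $\EC$ that vanishes on $\Gamma$.

Indeed, let $d$ be the distance to a slight prolongation of $\Gamma$. Then $d^2$ is smooth and strictly subharmonic near the closure of a small neighborhood $O$ of $\Gamma$. Since $\Gamma$ is polynomially convex, there is a smooth strictly subharmonic $h$ that is negative on $\Gamma$ and positive outside $O$ \cite[Theorem 2.6.11]{Ho}. Compose $h$ with a smooth convex function that vanishes on $(-\infty,0]$ and has positive derivative on $(0,\infty)$. Then add a small multiple of $d^2$, cut off outside a neighborhood of $\overline O$.

By Vitali's covering theorem, choose finitely many disjoint small sets $B_i=\{\phi_i\le r_i^2\}$ that cover all but $\delta/4$ of the volume of $\MV$. Here $\phi_i=|z|^2+O(|z|^3)$ is a potential of $\omega_0$ in a chart around $B_i$. Choose $c_i'<c_i<r_i^2$ so that the sets $\{\phi_i<c_i'\}$ cover all but $\delta/2$ of the volume. Put
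\[\psi=\max(c_i-\phi_i,0)\quad\text{on }B_i,\qquad\psi=0\quad\text{elsewhere}.\]
This function is $\omega_0$-plurisubharmonic, and $\omega_0+\ddb\psi=0$ on each $\{\phi_i<c_i\}$.

Cover the coordinate projections of the $B_i$ by finitely many squares of a fine grid in $\EC$. In each square take the arcs of Lemma \ref{lem:large}, with a small parameter $\delta_1\le\delta$. Let $\Gamma_j$ be the union of the arcs $\gamma_j$, for $j=0,1$. On $B_i$ define
\[\varphi_j=\widetilde{\max}\Big(c_i+\kappa\sum_{l=1}^n\rho_{\Gamma_j}(z_l),\ \phi_i\Big)-\phi_i,\]
where $\widetilde{\max}\ge\max$ is a regularized maximum.

If $\kappa>0$ and the regularization parameter are small, $\varphi_j$ vanishes near $\partial B_i$. Extended by zero, it belongs to $\MH$. It satisfies $\varphi_j\ge\psi$, with equality on $\Gamma_j^n\cap\{\phi_i<c_i'\}$.

Consider each product $Q_1\times\dots\times Q_n$ of closed squares that is contained in some $\{\phi_i<c_i'\}$. Apply Lemma \ref{lem:trap} to products of the strips of Lemma \ref{lem:large}. We obtain
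\[\Phi=\psi\qquad\text{on }[\delta,1-\delta]\times U_{Q_1}\times\dots\times U_{Q_n}.\]
Let $U$ be the union of the sets $U_{Q_1}\times\dots\times U_{Q_n}$. If the grid is fine and $\delta_1$ is small, the complement of $U$ has volume less than $\delta$.\qed

\appendix
\section{Holomorphic Strips in the Plane}\label{sec:plane}
The strips come from cutting a planar domain along a slit of variable length. Slit domains also underlie the example of \cite{RWN}. The one-parameter families used here are the index-two bigons familiar from Floer theory on surfaces.

Let $\gamma_0,\gamma_1$ be smooth embedded curves in $\EC$. A \emph{reflex bigon} is a Jordan domain $G$ bounded by arcs $\alpha_0\subset\gamma_0$ and $\alpha_1\subset\gamma_1$ such that:
\begin{itemize}
\item the two arcs meet transversally at their two common endpoints;
\item at one of these endpoints, $a$, the interior angle exceeds $\pi$.
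\end{itemize}
Each $\gamma_j$, continued past $a$, then enters $G$. A \emph{$j$-slit} is a compact arc $s$ of this continuation that starts at $a$ and otherwise lies in $G$.

Let $m$ be the bounded harmonic function on $G$ with boundary values $0$ on $\alpha_0$ and $1$ on $\alpha_1$. Let $m_s$ be the bounded harmonic function on $G\setminus s$ with the same values on $\alpha_0$ and $\alpha_1$, and with value $j$ on $s$.

A \emph{strip through $(t,z)$} is a continuous map $u:\overline\MS\to\overline G$, holomorphic in $\MS$, with $u(t)=z$ and $u(\{\Ree\zeta=j\})\subset\gamma_j$ for $j=0,1$.

\begin{lemma}\label{lem:slit}
Let $s$ be a slit, let $z\in G\setminus s$, and let $t$ lie in the closed interval with endpoints $m(z)$ and $m_s(z)$. Then there is a strip through $(t,z)$.
\end{lemma}

\begin{proof}
Let $s'$ range over the initial subarcs of $s$, including the single point $a$. The value $m_{s'}(z)$ depends continuously on $s'$. Indeed, lengthening $s'$ changes it by at most the harmonic measure of the added piece, and this tends to $0$ with the diameter of the piece. So we can choose $s'$ with $m_{s'}(z)=t$.

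The domain $G\setminus s'$ is simply connected and has locally connected boundary. Its circle of prime ends consists of two arcs, one lying over $\gamma_0$ and one over $\gamma_1$. Take the conformal map $u:\MS\to G\setminus s'$ that sends the two boundary lines to these arcs. It extends continuously to $\overline\MS$ by Carath\'eodory's theorem, and $\Ree u^{-1}=m_{s'}$. After a vertical translation, $u(t)=z$.
\end{proof}

\begin{lemma}\label{lem:spiral}
Let $0<\delta_1,r_0<1$. There is a smooth real function $\sigma$ on $\EC/2\pi\mathbb Z$, equal to $\Imm z$ for $|\Imm z|\ge2r_0$, with the following properties.
\begin{enumerate}
\item[(i)] The set $\gamma_1=\{\sigma=0\}$ is a real-analytic closed curve, on which $d\sigma\ne0$.
\item[(ii)] For an absolute constant $C$, the function $k=\sigma^2-(\Imm z)^2$ satisfies
\begin{align}\label{eq:k}
|k|\le Cr_0^2,\qquad|Dk|\le Cr_0,\qquad|D^2k|\le C,\qquad|k_{z\overline z}|\le\delta_1.
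\end{align}
\item[(iii)] The curves $\gamma_0=\{\Imm z=0\}$ and $\gamma_1$ bound a reflex bigon $G\subset\{|z|<r_0\}$. There are nonempty sets $U_t\subset G$, $0<t<1$, such that $\{(t,z)\mid z\in U_t\}$ is open and a strip passes through each of its points.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a smooth function $\vartheta$ on $\ER$ such that:
\begin{itemize}
\item $\vartheta=3\pi/2$ on $(-\infty,-3]$;
\item $\vartheta'<0$ on $(-3,-2]$, and $\vartheta(-2)=0$;
\item $\vartheta=0$ on $[-1,\infty)$.
\end{itemize}
For small $\kappa>0$ put $\theta(r)=\vartheta(\kappa\log(r/r_0))$. Define
\[\sigma(z)=\Imm\big(e^{-\sqrt{-1}\theta(|z|)}z\big)\quad\text{for }|z|<r_0,\]
and $\sigma=\Imm z$ on the rest of the cylinder. The map $z\mapsto e^{-\sqrt{-1}\theta(|z|)}z$ is a diffeomorphism, so $\{\sigma=0\}$ is a smooth closed curve on which $d\sigma\neq0$. In the disc,
\[k=\tfrac12\Ree\big[(1-e^{-2\sqrt{-1}\theta})z^2\big],\qquad|D^j\theta|\le C\kappa|z|^{-j}\quad(j=1,2).\]
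Since $z^2$ is holomorphic, every term of $k_{z\overline z}$ contains a derivative of $\theta$. So $|k_{z\overline z}|\le C\kappa$. For small $\kappa$, (\ref{eq:k}) holds with $\delta_1/2$ in place of $\delta_1$.

Let $r_1=r_0e^{-2/\kappa}$. The domain
\[G=\{re^{\sqrt{-1}\alpha}\mid0<r<r_1,\ 0<\alpha<\theta(r)\}\]
is a reflex bigon. Its angle at $0$ is $3\pi/2$, and the corner at $r_1$ is transversal because $\theta'(r_1)\ne0$.

Now approximate $\sigma$ in $C^2$ on $\{|\Imm z|\le2r_0\}$ by a real-analytic function. Patch the approximation to $\Imm z$ in $\{\frac32r_0\le|\Imm z|\le2r_0\}$, where neither function vanishes. This gives (i). If the approximation is close enough, (ii) is preserved. The reflex bigon also persists, because its corners are transversal. We keep the notation $\sigma$ and $G$.

Fix a $0$-slit $s$ of positive length. By the maximum principle, $m_s<m$ on $G\setminus s$. Put
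\[U_t=\{z\in G\setminus s\mid m_s(z)<t<m(z)\}.\]
The level curve $\{m=t\}$ joins the two corners, so it contains a point outside $s$. At that point $m_s<t$, and arbitrarily near it there are points with $m>t$. Thus $U_t\ne\emptyset$. Openness is clear, and Lemma \ref{lem:slit} provides the strips.
\end{proof}

\begin{lemma}\label{lem:large}
Let $Q$ be a closed square and let $0<\delta_1<\frac12$. There are compact smooth arcs $\gamma_0,\gamma_1$ in the interior of $Q$, a reflex bigon $G\subset Q$ for these arcs, and an open set $U_Q\subset G$ with $|Q\setminus U_Q|<\delta_1|Q|$, such that a strip passes through every point of $[\delta_1,1-\delta_1]\times U_Q$.
\end{lemma}

\begin{proof}
Choose a reflex bigon $G$ compactly contained in the interior of $Q$, and a number $d_1>0$, such that
\[G'=\{z\in G\mid\dist(z,\partial G)>d_1\}\]
has area greater than $(1-\delta_1)|Q|$. Prolong each boundary arc $\alpha_j$ past the corner $a$ by a smooth slit $s_j$ that comes within distance $d\ll d_1$ of every point of $G$. The two slits may cross each other. Put $\gamma_j=\alpha_j\cup s_j$ and $U_Q=G'\setminus(s_0\cup s_1)$.

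For $z\in U_Q$, each slit joins the disc of radius $d$ about $z$ to the complement of the disc of radius $d_1$. By Beurling's projection theorem,
\[m_{s_0}(z)\le C\sqrt{d/d_1},\qquad m_{s_1}(z)\ge1-C\sqrt{d/d_1}.\]
For small $d$, the interval $[m_{s_0}(z),m_{s_1}(z)]$ contains $[\delta_1,1-\delta_1]$. It also contains $m(z)$. Apply Lemma \ref{lem:slit} with $s_0$ if $t\le m(z)$, and with $s_1$ otherwise.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BB} R. Berman and B. Berndtsson, Convexity of the K-energy on the space of K\"ahler metrics and uniqueness of extremal metrics, J. Amer. Math. Soc. 30 (2017), 1165--1196.
\bibitem{Bl} Z. B\l ocki, On geodesics in the space of K\"ahler metrics, in Advances in Geometric Analysis, Adv. Lect. Math. 21, International Press, 2012.
\bibitem{Ca} H. Cartan, Vari\'et\'es analytiques r\'eelles et vari\'et\'es analytiques complexes, Bull. Soc. Math. France 85 (1957), 77--99.
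\bibitem{Ch} X. X. Chen, The space of K\"ahler metrics, J. Differential Geom. 56 (2000), 189--234.
\bibitem{CFH} X. X. Chen, M. Feldman and J. Hu, Geodesic convexity of small neighborhood in the space of K\"ahler potentials, J. Funct. Anal. 279 (2020), 108603.
\bibitem{CLP} X. X. Chen, L. Li and M. P\u aun, Approximation of weak geodesics and subharmonicity of Mabuchi energy, Ann. Fac. Sci. Toulouse Math. 25 (2016).
\bibitem{CTW} J. Chu, V. Tosatti and B. Weinkove, On the $C^{1,1}$ regularity of geodesics in the space of K\"ahler metrics, Ann. PDE 3 (2017), Paper No. 15.
\bibitem{Da} T. Darvas, A decade of metric geometry in the space of K\"ahler metrics, arXiv:2604.18981.
\bibitem{DL} T. Darvas and L. Lempert, Weak geodesics in the space of K\"ahler metrics, Math. Res. Lett. 19 (2012), 1127--1135.
\bibitem{Do} S. K. Donaldson, Symmetric spaces, K\"ahler geometry and Hamiltonian dynamics, Amer. Math. Soc. Transl. Ser. 2, 196 (1999), 13--33.
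\bibitem{Gr} H. Grauert, On Levi's problem and the imbedding of real-analytic manifolds, Ann. of Math. 68 (1958), 460--472.
\bibitem{GSt} V. Guillemin and M. Stenzel, Grauert tubes and the homogeneous Monge-Amp\`ere equation, J. Differential Geom. 34 (1991), 561--570.
\bibitem{GS} W. Guo and Z. Sheng, Branched covers and fiberwise degeneration along weak K\"ahler geodesics, arXiv:2611.07451.
\bibitem{Ho} L. H\"ormander, An Introduction to Complex Analysis in Several Variables, 3rd ed., North-Holland, 1990.
\bibitem{Hu1} J. Hu, A metric lower bound estimate for geodesics in the space of K\"ahler potentials, arXiv:2208.13651.
\bibitem{Hu2} J. Hu, The preservation of convexity by geodesics in the space of K\"ahler potentials on complex affine manifolds, arXiv:2211.12678.
\bibitem{LV} L. Lempert and L. Vivas, Geodesics in the space of K\"ahler metrics, Duke Math. J. 162 (2013), 1369--1381.
\bibitem{Li} L. Li, Approximation of weak geodesics and subharmonicity of Mabuchi energy, II: $\varepsilon$-geodesics, arXiv preprint, 2021.
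\bibitem{Lu} Y.-C. Lu, Holomorphic mappings of complex manifolds, J. Differential Geom. 2 (1968), 299--312.
\bibitem{RWN} J. Ross and D. Witt Nystr\"om, On the maximal rank problem for the complex homogeneous Monge-Amp\`ere equation, Anal. PDE 12 (2019), 493--503.
\bibitem{Se} S. Semmes, Complex Monge-Amp\`ere and symplectic manifolds, Amer. J. Math. 114 (1992), 495--550.
\bibitem{XY} X. Xiao and Q. Yao, Spatial degeneracy along weak geodesics in the space of K\"ahler potentials, arXiv:2611.00744.
\end{thebibliography}

\end{document}
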